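\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\mc}{maxcut}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sign}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\cgw}{c_{\mathrm{GW}}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The Approximation Ratio of Subexponential LPs for Max-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
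We prove that the degree-$n^\alpha$ Sherali-Adams linear program has approximation ratio $\frac12+\Theta(\alpha\log\frac2\alpha)$ for Max-Cut. The previous guarantee, due to Hopkins, Schramm and Trevisan, was $\frac12+\exp(-O(1/\alpha^3))$. Both the algorithmic bound and the matching integrality gap are new. Together they imply that the smallest linear program with ratio $\frac12+\e$ has size $\exp(n^{\Theta(\e/\log(1/\e))})$.

As $\alpha\to1$ our guarantee tends to the Goemans-Williamson constant $0.878\ldots$, and degree $\sqrt n$ already gives $0.78$. We also show that subexponential linear programs achieve the $1-O(\sqrt\e)$ guarantee for nearly bipartite graphs, certify expansion within a constant factor of the eigenvalue bound, and beat a random assignment for every $2$-CSP. The algorithmic results come from a local-to-global theorem for matrices whose principal submatrices of order $n^\alpha$ are positive semidefinite.
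\end{abstract}

\section{Introduction}

Max-Cut asks for a bipartition of the vertices of a graph that separates as large a fraction of the edges as possible. A random bipartition gives a $\frac12$-approximation. The semidefinite program (SDP) of Goemans and Williamson \cite{GW} gives ratio $\cgw=0.878\ldots$. Beating $\cgw$ is Unique-Games hard \cite{KKMO}, and NP-hard according to a recent preprint \cite{Ope26}.

Linear programs (LPs) were long thought unable to improve on $\frac12$. Charikar, Makarychev and Makarychev \cite{CMM} showed that the Sherali-Adams hierarchy needs degree $n^{\Omega_\e(1)}$ to reach ratio $\frac12+\e$, and Kothari, Meka and Raghavendra \cite{KMR} transferred this bound to all extended formulations. O'Donnell and Schramm \cite{OS} then found that degree $n^\alpha$ suffices to certify that good expanders have no large cut. (See \cite{KL} for a recent development of their method for semirandom CSPs.)

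Hopkins, Schramm and Trevisan \cite{HST} treated arbitrary graphs. They proved that for every $\alpha>0$, degree $n^\alpha$ achieves ratio $\frac12+\exp(-O(1/\alpha^3))$, which to our knowledge has remained the best bound. Their rounding cuts most edges at random, so it stays close to $\frac12$ even when $\alpha$ is close to $1$. They left open the true dependence on $\alpha$, and asked whether subexponential LPs can match the finer guarantees of SDPs.

In this paper we determine the dependence on $\alpha$ up to a constant factor, and we show that subexponential LPs come arbitrarily close to the Goemans-Williamson SDP.

\subsection{Our Results}

Write $\SA_k(G)$ for the value of the degree-$k$ Sherali-Adams relaxation. For $\alpha\in(0,1]$ let
\[
R(\alpha)=\liminf_{n\to\infty}\ \inf_G\ \frac{\mc(G)}{\SA_{\lceil n^\alpha\rceil}(G)},
\]
where $G$ ranges over weighted graphs on $n$ vertices.

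\begin{theorem}[Main Result for Max-Cut]\label{thm:main}
$R(\alpha)=\frac12+\Theta(\alpha\log\frac2\alpha)$ for $\alpha\in(0,1]$. More precisely, as $\alpha\to0$,
\[
\left(\tfrac12-o(1)\right)\alpha\ln\tfrac1\alpha\ \le\ R(\alpha)-\tfrac12\ \le\ (3+o(1))\,\alpha\ln\tfrac1\alpha .
\]
\end{theorem}

\begin{corollary}[Extension Complexity]\label{cor:xc}
For every sufficiently small fixed $\e>0$, the smallest LP relaxation of Max-Cut with ratio $\frac12+\e$, in the model of \cite{KMR}, has size $\exp(n^{\Theta(\e/\log(1/\e))})$.
\end{corollary}

We also have explicit bounds for every $\alpha$. They involve the constant
\[
C_\alpha=1+\sup_{\gamma\ge0}\frac{\cosh((1-\alpha)\gamma)-1}{\cosh\gamma+1},
\]
which satisfies $C_\alpha\le1+(1-\alpha)^2$ and $C_{1/2}=\frac98$.

\begin{theorem}[Approaching Goemans-Williamson]\label{thm:explicit}
For every $\alpha\in(0,1]$,
\[
R(\alpha)\ \ge\ \max\left\{\frac1{1+\alpha^\alpha},\ \frac{\cgw}{C_\alpha}\right\}.
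\]
In particular $R(\frac12)>0.78$ and $R(1-\delta)\ge\cgw-\delta^2$.
\end{theorem}

These algorithmic bounds use only one property of a Sherali-Adams solution. Call a symmetric matrix \emph{$k$-locally PSD} if its principal submatrices of order at most $k$ are positive semidefinite. A \emph{correlation matrix} is a PSD matrix with unit diagonal.

\begin{theorem}[Local-to-Global Theorem]\label{thm:ltg}
Let $k\ge2$, $\beta\in(0,1]$ and $\eta=6n^\beta/(k-1)$. For every $k$-locally PSD $n\times n$ matrix $M$ with unit diagonal, there is a correlation matrix $Y$ such that, for all $i,j$ and both choices of sign,
\begin{align}
1\pm M_{ij}&\le C_\beta\,(1\pm Y_{ij})+3\eta,\label{eq:a}\\
\beta\,(1\pm Y_{ij})&\le 1\pm M_{ij}+2\eta,\label{eq:b}\\
|M_{ij}-Y_{ij}|&\le\min\{\beta^\beta,(1-\beta)^2\}+2\eta.\label{eq:c}
\end{align}
\end{theorem}

Theorem~\ref{thm:ltg} also applies to the three open problems listed in \cite{HST}.

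\begin{theorem}[Further Consequences]\label{thm:more}
Fix $\alpha\in(0,1]$ and $\e>0$, let $k=\lceil n^\alpha\rceil$, and let $n$ be large.
\begin{enumerate}
\item \emph{(Refined approximations.)} If $\SA_k(G)\ge1-\e$, then $\mc(G)\ge1-\sqrt{\e/\alpha}-o(1)$. If $\SA_k(G)\ge\frac12+\e$ and $(1-\alpha)^2\le\e$, then $\mc(G)\ge\frac12+\Omega(\e/\log(1/\e))$.
\item \emph{(Expansion.)} Let $G$ have stationary measure $\mu$, and let $\lambda_2$ be the second smallest eigenvalue of its normalized Laplacian. All $k$-local Boolean random variables satisfy
\[
\E_{i\sim j}\Pr[X_i\ne X_j]\ \ge\ \left(\tfrac12\alpha\lambda_2-o(1)\right)\E_{i,j\sim\mu}\Pr[X_i\ne X_j].
\]
\item \emph{(General $2$-CSPs.)} Suppose $(1-\alpha)^2\le\e/(5q^2)$. If the degree-$k$ value of a $2$-CSP over $[q]$ exceeds the value of a random assignment by $\e$, then the optimum exceeds it by some $\e'(q,\e)>0$.
\end{enumerate}
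\end{theorem}

Part 2 says that the LP certifies roughly an $\frac\alpha2$ fraction of the expansion that the second eigenvalue certifies. Part 3 is an LP analogue of H\aa stad's theorem \cite{Has}.

\subsection{Overview of the proofs}

\paragraph{Short squares.}
An SDP certificate is a sum of squares of linear forms. Sherali-Adams cannot use such a square if it involves more than $k$ variables. It can, however, use a random $k$-term sample of the linear form, and the error is governed by the $\ell_1$ norm of the coefficients. So we look for sums of squares whose coefficient vectors are short in $\ell_1$.

\paragraph{From $L^2$ to $L^p$.}
A matrix $H$ is PSD when $e^{-tH}$ contracts $L^2$. Suppose that $e^{-tH}$ also contracts $L^p$ for some $p>2$. Then $H^{1/2}$ is bounded on $L^p$, so its rows have $\ell_1$ norm about $n^{1/p}$. The identity $H=H^{1/2}H^{1/2}$ is then a sum of squares that Sherali-Adams can use at degree about $n^{2/p}$. The substitution $f\mapsto\sgn(f)|f|^{p/2}$ turns any dual SDP solution into a matrix of this kind. Its cost is measured, one edge at a time, by an inequality in two real variables.

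\paragraph{The integrality gap.}
On a tree there is a distribution that cuts each edge independently with probability $\frac{1+\rho}2$. We imitate it on a sparse random graph. The obstacle is that a path of length $t$ carries a correlation $\pm\rho^t$ between its endpoints, and a small set of vertices cannot account for all the paths that join its members. We add correction terms that cancel the contributions of long paths \emph{exactly}, which gives consistency. The corrections change every local probability by a factor of $1+o(1)$, which gives positivity.

\subsection{Discussion}

Our analysis uses neither conditioning nor graph partitioning, the two main tools of \cite{HST}. It is closer to \cite{OS}, which also averages local PSD constraints along random walks. The sampling step is Maurey's method \cite{Pis}; random sparsification was applied to locally PSD matrices in \cite{BDMS}. The facts we use about semigroups are classical \cite{LP,Bal}, and our two-variable inequality is a two-sided form of the Stroock-Varopoulos inequality \cite{Var}. The matrix $Y$ of Theorem~\ref{thm:ltg} can be computed by an SDP of polynomial size. This SDP serves only to round; the certificate is the LP value.

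Our gap instances are random graphs, as in \cite{ABLT,CMM}, and like those works we exploit long paths of degree-two vertices in small subgraphs. The local distributions in \cite{CMM} come from hyperplane rounding, which turns a loss of $\e$ per edge into $\sqrt\e$. A tight bound cannot afford this, so our construction is different. Its closure operation follows \cite{SS,Hru}, and its inclusion-exclusion resembles the cluster method of \cite{GJ}.

\paragraph{Open Problems}
\begin{enumerate}
\item \emph{The leading constant.} We do not close the gap between $\frac12$ and $3$ in Theorem~\ref{thm:main}. We expect $\frac12$ to be correct.
\item \emph{Reaching Goemans-Williamson.} Is $R(\alpha)\ge\cgw$ for some $\alpha<1$?
\item \emph{$2$-CSPs at small degree.} Part 3 of Theorem~\ref{thm:more} needs $\alpha$ close to $1$. Is there a nontrivial approximation for every $2$-CSP and every $\alpha>0$?
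\end{enumerate}

\subsection*{Organization}
Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:upper} proves Theorems~\ref{thm:explicit} and~\ref{thm:ltg} and the algorithmic half of Theorem~\ref{thm:main}. Section~\ref{sec:gap} constructs the integrality gap and completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:xc}. Section~\ref{sec:more} proves Theorem~\ref{thm:more}. The appendix verifies the properties of random graphs that we need.

\section{Preliminaries}\label{sec:prelim}

For a vector or matrix, $|\cdot|_1$ is the sum of the absolute values of its entries, and $\ip{\cdot,\cdot}$ is the entrywise inner product. We write $t^{[s]}=\sgn(t)|t|^s$, and apply this coordinatewise to vectors.

\subsection{Graphs and Sherali-Adams Linear Programs}

A graph is a symmetric nonnegative matrix $w$ with zero diagonal and $|w|_1=1$. We write $i\sim j$ for a pair drawn from $w$. The stationary measure is $\mu_i=\sum_jw_{ij}$. The cut $x\in\{\pm1\}^n$ has value $\frac12(1-x^\top wx)$.

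\begin{definition}[Local random variables]
A family of \emph{$k$-local random variables} $X_1,\dots,X_n$ consists of a distribution for $(X_i)_{i\in S}$ for every $|S|\le k$, such that these distributions agree on intersections. The value $\SA_k(G)$ is the maximum of $\E_{i\sim j}\Pr[X_i\ne X_j]$ over $k$-local $\pm1$ variables. It is computed by an LP of size $n^{O(k)}$.
\end{definition}

The moment matrix $M_{ij}=\E X_iX_j$ of such a family is $k$-locally PSD with unit diagonal, and the objective value is $\frac12(1-\ip{w,M})$. A $2$-locally PSD matrix with unit diagonal has entries in $[-1,1]$.

\subsection{Semidefinite Programs}

For symmetric $W$ with zero diagonal, let $\sdp(W)$ be the maximum of $\ip{W,Y}$ over correlation matrices $Y$.

\begin{fact}[Duality]\label{fact:dual}
There is a diagonal matrix $D\succeq W$ with $\Tr D=\sdp(W)\le|W|_1$. Its entries are nonnegative.
\end{fact}

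\begin{fact}[Rounding \cite{GW,CW}]\label{fact:round}
For every correlation matrix $Y$, hyperplane rounding gives a random $x\in\{\pm1\}^n$ with $\Pr[x_i\ne x_j]=\frac1\pi\arccos Y_{ij}\ge\cgw\frac{1-Y_{ij}}2$. Moreover, a graph with $\sdp(-w)=\lambda>0$ has a cut of value $\frac12+\Omega(\lambda/\ln(2/\lambda))$.
\end{fact}

\subsection{Semigroups}

Given a positive probability vector $\mu\in\R^n$, let $\|\cdot\|_r$ denote both the $L^r(\mu)$ norm and the associated operator norm. Let $T_i$ be the $i$th row of a matrix $T$, viewed as a column vector. By concavity, $\sum_i\mu_i^{1-s}\le n^s$ for $s\in[0,1]$.

\begin{fact}\label{fact:semi}
Let $p\ge2$. Let $A$ be symmetric with $|A_i|_1\le c\mu_i$ for all $i$, and put $H=\diag(\mu)^{-1}A$.
\begin{enumerate}
\item[(i)] $H$ is self-adjoint on $L^2(\mu)$, and $\|H\|_r\le c$ for all $1\le r\le\infty$.
\item[(ii)] If $\ip{f^{[p-1]},Af}\ge\sigma\|f\|_p^p$ for all $f$, then $\|e^{-tH}\|_p\le e^{-\sigma t}$ for $t\ge0$.
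\item[(iii)] Every matrix $T$ satisfies $|T_i|_1\le\|T\|_\infty$ and $|T_i|_1\le\mu_i^{-1/p}\|T\|_p$.
\item[(iv)] If $T$ is self-adjoint on $L^2(\mu)$, then $\diag(\mu)T^2=\sum_i\mu_iT_iT_i^\top$.
\end{enumerate}
\end{fact}
\begin{proof}
For (i), the case $r=\infty$ is immediate. Otherwise $|(Hf)_i|^r\le c^{r-1}\sum_j|H_{ij}||f_j|^r$ by Jensen's inequality; sum against $\mu$ and use the symmetry of $A$. For (ii), $f_t=e^{-tH}f$ satisfies $\frac d{dt}\|f_t\|_p^p=-p\ip{f_t^{[p-1]},Af_t}$. For (iii), apply $T$ to the vector $\sgn(T_i)$ and look at coordinate $i$. For (iv), use $\diag(\mu)T=T^\top\diag(\mu)$.
\end{proof}

\section{Approximation Guarantees for Max-Cut}\label{sec:upper}

Throughout this section $\beta\in(0,1]$ and $p=2/\beta$. We first state the three ingredients of the proof.

\paragraph{Sampling.}
Locally PSD matrices are nearly nonnegative on vectors that are short in $\ell_1$.

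\begin{lemma}\label{lem:sample}
If $M$ is $k$-locally PSD with unit diagonal and $k\ge2$, then $z^\top Mz\ge-|z|_1^2/(k-1)$ for all $z$.
\end{lemma}

\paragraph{Short squares.}
Call a symmetric matrix $A$ \emph{$p$-accretive} if $\ip{f^{[p-1]},Af}\ge0$ for all $f\in\R^n$. For $p=2$ this means that $A$ is PSD.

\begin{lemma}\label{lem:squares}
Every $p$-accretive $n\times n$ matrix can be written as $A=\sum_iz_iz_i^\top$ with $\sum_i|z_i|_1^2\le3n^\beta|A|_1$.
\end{lemma}

\paragraph{A two-point inequality.}
Let $\Gamma_\beta\subseteq[-1,1]^2$ be the closed convex hull of the points
\begin{equation}\label{eq:points}
\pm\left(\frac1{\cosh\gamma},\ \frac{\cosh((1-\beta)\gamma)}{\cosh\gamma}\right),\qquad\gamma\ge0 .
\end{equation}
Its support function $h(u,v)=\max_{(y,m)\in\Gamma_\beta}(uy+vm)$ satisfies $0\le h(u,v)\le|u|+|v|$.

\begin{lemma}\label{lem:two}
For all real $a,b,u,v$,
\begin{equation}\label{eq:two}
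u\,a^{[p/2]}b^{[p/2]}+v\,\frac{a\,b^{[p-1]}+a^{[p-1]}b}2\ \le\ h(u,v)\,\frac{|a|^p+|b|^p}2 .
\end{equation}
Moreover $C_\beta\le1+\min\{\beta^\beta,(1-\beta)^2\}$, and every $(y,m)\in\Gamma_\beta$ satisfies
\begin{equation}\label{eq:shape}
\beta(1\pm y)\le1\pm m\le C_\beta(1\pm y),\qquad|m-y|\le\min\{\beta^\beta,(1-\beta)^2\}.
\end{equation}
\end{lemma}

\paragraph{Putting things together.}
If Theorem~\ref{thm:ltg} failed for $M$, then duality and Lemma~\ref{lem:two} would give a $p$-accretive matrix with a noticeably negative inner product with $M$. Lemmas~\ref{lem:sample} and~\ref{lem:squares} rule this out. Hyperplane rounding then gives Theorem~\ref{thm:explicit}. A variant of the argument, which uses $L^\infty$ together with $L^p$, gives the constant $\frac12$ in Theorem~\ref{thm:main}.

\subsection{Proofs of the three lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Assume $|z|_1=1$. Draw $i_1,\dots,i_k$ independently with $\Pr[i_s=i]=|z_i|$, and let $y=\sum_s\sgn(z_{i_s})e_{i_s}$. This vector has at most $k$ nonzero entries, so $0\le\E y^\top My=k+k(k-1)z^\top Mz$.
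\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:squares}]
Delete the zero rows and columns of $A$, and scale so that $|A|_1=1$. Put $\mu_i=|A_i|_1$ and $H=\diag(\mu)^{-1}A$. By Fact~\ref{fact:semi}, $\|H\|_p\le1$ and $\|e^{-tH}\|_p\le1$ for all $t\ge0$. In particular $H$ has no negative eigenvalue. Since $I-e^{-tH}=\int_0^tHe^{-sH}ds$, we have $\|I-e^{-tH}\|_p\le\min\{t,2\}$. By the spectral theorem,
\[
T:=H^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(I-e^{-tH})\,t^{-3/2}\,dt,
\qquad\text{so}\qquad
\|T\|_p\le\frac{4\sqrt2}{2\sqrt\pi}<\sqrt3 .
\]
By Fact~\ref{fact:semi}(iv), $A=\sum_iz_iz_i^\top$ with $z_i=\sqrt{\mu_i}\,T_i$. By Fact~\ref{fact:semi}(iii), $\sum_i|z_i|_1^2\le3\sum_i\mu_i^{1-2/p}\le3n^\beta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Let $\theta=1-\beta$. Inequality \eqref{eq:two} is trivial if $ab=0$. Otherwise write $|a|^{p/2}=se^{\gamma/2}$ and $|b|^{p/2}=se^{-\gamma/2}$. Then
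\[
|ab|^{p/2}=s^2,\qquad\tfrac12\left(|a||b|^{p-1}+|a|^{p-1}|b|\right)=s^2\cosh\theta\gamma,\qquad\tfrac12\left(|a|^p+|b|^p\right)=s^2\cosh\gamma .
\]
After division by $s^2\cosh\gamma$, the left side of \eqref{eq:two} equals $uy+vm$ for one of the points \eqref{eq:points}, namely the one with sign $\sgn(ab)$. This proves \eqref{eq:two}.

By convexity and symmetry, it suffices to check \eqref{eq:shape} at the points \eqref{eq:points} with sign $+$. There $0\le y\le m$. This gives $\beta(1+y)\le1+m$ and $1-m\le C_\beta(1-y)$, while $1+m\le C_\beta(1+y)$ is the definition of $C_\beta$. Comparing power series shows $\cosh\theta\gamma-1\le\theta^2(\cosh\gamma-1)$, that is, $m-y\le\theta^2(1-y)$. Hence $m-y\le\theta^2$ and $1-m\ge(1-\theta^2)(1-y)\ge\beta(1-y)$. Finally, with $t=e^{-\gamma}\le1$,
\[
m-y=\frac{t^\beta+t^{2-\beta}-2t}{1+t^2}\le t^\beta-t\le\beta^\beta,
\]
because $t^\beta$ lies below its tangent at $t=\beta$. The bound on $C_\beta$ follows from $C_\beta-1=\sup\frac{m-y}{1+y}$.
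\end{proof}

\subsection{The local-to-global theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ltg}]
We claim that some correlation matrix $Y$ has $(Y_{ij},M_{ij})\in\Gamma_\beta+[-\eta,\eta]^2$ for all $i\ne j$. Together with \eqref{eq:shape} and $C_\beta\le2$, this gives \eqref{eq:a}--\eqref{eq:c}; the case $i=j$ is trivial.

Suppose there is no such $Y$. Separating two disjoint compact convex sets, we find symmetric matrices $V,W$ with zero diagonal such that
\begin{equation}\label{eq:sep}
-\sdp(-V)+\ip{W,M}\ >\ \sum_{i,j}h(V_{ij},W_{ij})+\eta N,\qquad N:=|V|_1+|W|_1 .
\end{equation}
By Fact~\ref{fact:dual} there is a diagonal $D\succeq-V$ with $\Tr D=\sdp(-V)$. Let $\Delta$ be diagonal with $\Delta_{ii}=\sum_jh(V_{ij},W_{ij})$, and set $A=\Delta+D-W$.

Given $f$, put $g=f^{[p/2]}$. Summing \eqref{eq:two} over all pairs $i,j$ gives
\[
\ip{f^{[p-1]},Wf}\le\sum_i\Delta_{ii}|f_i|^p-g^\top Vg\le\sum_i(\Delta_{ii}+D_{ii})|f_i|^p .
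\]
So $A$ is $p$-accretive. Also $|A|_1\le N+|V|_1+|W|_1=2N$. Lemmas~\ref{lem:sample} and~\ref{lem:squares} now give $\ip{A,M}\ge-6n^\beta N/(k-1)=-\eta N$. But \eqref{eq:sep} says that $\ip{A,M}<-\eta N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Take $k=\lceil n^\alpha\rceil$ and $\beta=\alpha-1/\sqrt{\ln n}$, so that $\beta\to\alpha$ and $\eta\to0$. Apply Theorem~\ref{thm:ltg} to the moment matrix of an optimal solution, and round $Y$ by a hyperplane. Fix an edge $ij$. Let $c=(1-M_{ij})/2$ be its LP value, and let $P$ be the probability that it is cut.

By \eqref{eq:a}, $P\ge\cgw c/C_\beta-2\eta$. We claim that also $P\ge c/(1+\beta^\beta)-2\eta$. If $Y_{ij}\ge0$, then $P\ge(1-Y_{ij})/2$, and the claim follows from \eqref{eq:a}. If $Y_{ij}<0$, then $P\ge\frac12+|Y_{ij}|/\pi$, while \eqref{eq:c} gives $c\le\frac12(1+\beta^\beta+|Y_{ij}|)+\eta$. The claim follows because $2(1+\beta^\beta)\ge2(1+e^{-1/e})>\pi$.

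Now average over the edges and use $\SA_k(G)\ge\frac12$. We have $C_\beta\to C_\alpha$, because the quotient defining $C_\beta$ tends to $0$ as $\gamma\to\infty$, uniformly for $\beta\ge\alpha/2$. For the numerical value, put $s=\cosh(\gamma/2)$; then $C_{1/2}=1+\max_{s\ge1}\frac{s-1}{2s^2}=\frac98$.
\end{proof}

\subsection{The guarantee for small degree}\label{sec:small}

Theorem~\ref{thm:explicit} already gives $R(\alpha)\ge\frac12+(\frac14-o(1))\alpha\ln\frac1\alpha$. To double the constant, we run the semigroup only for a finite time. We control it in $L^\infty$ up to that time, and bound the remainder in $L^p$.

\begin{lemma}\label{lem:finite}
Fix $\alpha,\beta\in(0,1)$, put $\kappa=1-\beta^\beta-\beta$, and fix $0<\e<2\alpha\kappa/(2\alpha+\beta)$. Let $w$ be a graph on at most $n$ vertices, none of them isolated, with $-w\preceq\beta\diag(\mu)$. Then every $\lceil n^\alpha\rceil$-locally PSD matrix $M$ with unit diagonal has $-\ip{w,M}\le1-\e+o(1)$ as $n\to\infty$, uniformly in $w$ and $M$.
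\end{lemma}
\begin{proof}
Let $k=\lceil n^\alpha\rceil$, $A=(1-\e)\diag(\mu)+w$ and $H=\diag(\mu)^{-1}A$. We must show that $\ip{A,M}\ge-o(1)$.

By \eqref{eq:shape}, $h(w_{ij},-w_{ij})\le\beta^\beta w_{ij}$. So with $g=f^{[p/2]}$, summing \eqref{eq:two} gives
\[
-\ip{f^{[p-1]},wf}\le-g^\top wg+\beta^\beta\|f\|_p^p\le(1-\kappa)\|f\|_p^p .
\]
By Fact~\ref{fact:semi}, $\|e^{-tH}\|_p\le e^{-(\kappa-\e)t}$, and $\|H\|_r\le2$ for all $r$. Since $\diag(\mu)^{-1}w$ is stochastic, $\|e^{-tH}\|_\infty\le e^{\e t}$.

Define $\tau$ by $e^{2\e\tau}=k/\ln n$. Multiply the identity
\[
H=2\int_0^\tau\left(He^{-tH}\right)^2dt+He^{-2\tau H}
\]
by $\diag(\mu)$ and pair it with $M$. The rows of $He^{-tH}$ have $\ell_1$ norm at most $2e^{\e t}$. By Fact~\ref{fact:semi}(iv) and Lemma~\ref{lem:sample}, the integral contributes at least
\[
-\frac8{k-1}\int_0^\tau e^{2\e t}dt\ \ge\ -\frac{4e^{2\e\tau}}{\e(k-1)}=-o(1).
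\]
By Fact~\ref{fact:semi}(iii) and $|M_{ij}|\le1$, the last term contributes at most
\[
2e^{-2(\kappa-\e)\tau}\sum_i\mu_i^{1-1/p}\ \le\ 2n^{\beta/2}(k/\ln n)^{-(\kappa-\e)/\e}
\]
in absolute value. This is $o(1)$, since the hypothesis on $\e$ says that $\alpha(\kappa-\e)/\e>\beta/2$.
\end{proof}

\begin{proof}[Proof of the lower bound on $R(\alpha)$ in Theorem~\ref{thm:main}]
Here $o(1)$ refers to the limit $n\to\infty$ followed by $\alpha\to0$. Put $\Lambda=\ln\frac1\alpha$ and $\beta=\alpha\Lambda^4$. Then $\kappa=(1-o(1))\beta\Lambda$, so Lemma~\ref{lem:finite} applies with some $\e=(2-o(1))\alpha\Lambda$.

Let $\lambda=\sdp(-w)$. If $\lambda>\alpha\Lambda^3$, then Fact~\ref{fact:round} gives $\mc(G)\ge\frac12+\Omega(\alpha\Lambda^2)$, which is more than we need.

Otherwise take a diagonal $D\succeq-w$ with $\Tr D=\lambda$. As long as some vertex $i$ has current weighted degree at most $D_{ii}/\beta$, delete it. This removes total weight at most $2\lambda/\beta\le2/\Lambda$. Every surviving vertex has degree greater than $D_{ii}/\beta$, so after rescaling the surviving graph satisfies the hypothesis of Lemma~\ref{lem:finite}. The LP therefore leaves at least an $(\frac12-o(1))\e$ fraction of the surviving weight uncut. Thus $\SA_k(G)\le1-(1-o(1))\alpha\Lambda$. Since $\mc(G)\ge\frac12$, the ratio is at least $\frac12+(\frac12-o(1))\alpha\Lambda$.
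\end{proof}

\section{A Matching Integrality Gap}\label{sec:gap}

\begin{theorem}\label{thm:gap}
Fix an integer $d\ge30$, reals $\rho\in(0,1)$ and $\delta\in(0,\frac15)$, and
\[
0<\alpha<\min\left\{\frac\delta2,\ \frac{(1-5\delta)\ln(1/\rho)}{6\ln(4d)}\right\}.
\]
For all large $n$ there is an unweighted $n$-vertex graph $G$ with $\mc(G)\le\frac12+\frac2{\sqrt d}$ and $\SA_{\lceil n^\alpha\rceil}(G)\ge\frac{1+\rho}2-o(1)$.
\end{theorem}

In this section paths and cycles are simple, and we identify them with their edge sets. We write $E(U)$ for the set of edges inside a vertex set $U$, and $\partial F$ for the set of vertices of odd degree in an edge set $F$.

\paragraph{The graph.}
Put $\ell=(1-2\delta)\ln n/\ln(4d)$. The following standard lemma is proved in Appendix~\ref{app:graph}.

\begin{lemma}\label{lem:graph}
For large $n$ there is an $n$-vertex graph $G$ with maximum degree at most $2d$, girth greater than $\ell$, and $\mc(G)\le\frac12+\frac2{\sqrt d}$, in which $|E(U)|\le(1+1/\ell)|U|$ whenever $|U|\le n^\delta$.
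\end{lemma}

Fix this graph. Fix also an integer $r$, independent of $n$, with $(1+(1-\rho)^{-2})^{1/r}\le\rho^{-\delta}$. Let $L$ be the largest even integer not exceeding $(1-\delta)\ell/3$, and set
\[
k=\lceil n^\alpha\rceil,\qquad K=\ell k/\delta,\qquad\chi=(2d)^{r+1},\qquad L'=L+2r\chi+2 .
\]
Since $(1-2\delta)^2(1-\delta)\ge1-5\delta$, the hypothesis on $\alpha$ gives, for large $n$,
\begin{equation}\label{eq:params}
3L'\le\frac\ell{1+\delta},\qquad K^2\le\rho^{-(1-2\delta)L},\qquad LK^2=o(n^\delta).
\end{equation}
The girth exceeds $3L$, so a path with at most $3L/2$ edges is determined by its endpoints.

\paragraph{Closed sets.}
Let $\phi(U)=|U|-(1-\frac{1+\delta}\ell)|E(U)|$. Lemma~\ref{lem:graph} gives $\phi(U)\ge\delta|U|/\ell$ for $|U|\le n^\delta$. Call $U$ \emph{closed} if $|U|\le K$ and $\phi(U')\ge\phi(U)$ for all $U'\supseteq U$ with $|U'|\le n^\delta$.

The empty set is closed. Every set $S$ with $|S|\le k$ lies in a closed set: a minimizer $U$ of $\phi$ among the supersets of $S$ of size at most $n^\delta$ has $|U|\le\ell\phi(S)/\delta\le K$.

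A closed set $U$ has $|E(U)|\le2K$. Moreover, if $N$ is a set of edges disjoint from $E(U)$ that touches $v\le n^\delta-K$ vertices outside $U$, then
\begin{equation}\label{eq:closed}
|N|-v\le(1+\delta)|N|/\ell .
\end{equation}

\paragraph{Rods.}
Greedily color the vertices with $\{1,\dots,\chi\}$ so that distinct vertices within distance $r$ get distinct colors. A \emph{rod} is a path with $L$ edges whose midpoint has a larger color than every other vertex within $r$ steps of it along the path. Rods have three properties.
\begin{enumerate}
\item[(R1)] \emph{Every path with $L'$ edges contains a rod that avoids its endpoints.} Start at the midpoint of the path, and repeatedly move to a larger color within $r$ steps along the path. This stops after fewer than $\chi$ moves, at the midpoint of such a rod.
\item[(R2)] \emph{A path or cycle with $t\ge L$ edges contains at most $t/r$ rods.} Indeed, their midpoints are more than $r$ steps apart.
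\item[(R3)] \emph{A rod whose endpoints lie in a closed set $U$ is contained in $E(U)$.} Otherwise its edges outside $E(U)$ form a set $N$ with $|N|-v\ge1$ and $|N|\le L$, contradicting \eqref{eq:closed}.
\end{enumerate}

\paragraph{The pseudomoments.}
For a set $\cQ$ of rods, let $Q$ be their union, and let $\mathrm{ends}(\cQ)$ be the set of their first and last edges. Call $\cQ$ \emph{admissible} if $Q$ has maximum degree at most $2$. For an edge set $F$ and a vertex set $T$, define
\[
\omega(F)=\rho^{|F|}\sum_{\substack{\cQ\text{ admissible}\\ \mathrm{ends}(\cQ)\subseteq F}}(-1)^{|\cQ|}\rho^{2|Q\setminus F|},
\qquad
m_T=\sum_{\substack{\partial F=T\\|F|\le2K}}(-1)^{|F|}\omega(F).
\]
The number $m_T$ will be the pseudomoment of $\prod_{i\in T}X_i$. The term $\cQ=\emptyset$ gives the weight $\rho^{|F|}$ of the process on a tree, and the other terms are the corrections. We need two lemmas about $\omega$.

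\begin{lemma}[Cancellation]\label{lem:cancel}
If $U$ is closed, $\partial F\subseteq U$, $|F|\le2K$ and $F\not\subseteq E(U)$, then $\omega(F)=0$.
\end{lemma}

\begin{lemma}[Positivity]\label{lem:pos}
Uniformly over closed sets $U$ and $\xi\in\{\pm1\}^{E(U)}$,
\[
\sum_{F\subseteq E(U)}\omega(F)\prod_{e\in F}\xi_e=(1+o(1))\prod_{e\in E(U)}(1+\rho\xi_e).
\]
\end{lemma}

\subsection{Cancellation}

\begin{proof}[Proof of Lemma~\ref{lem:cancel}]
Let $F^+$ be the union of $F$ with all rods whose first and last edges lie in $F$. Such a rod is determined by its endpoints, so $F^+$ has $O(LK^2)=o(n^\delta)$ vertices. Let $N=F^+\setminus E(U)$, which is nonempty, and let $v$ be the number of vertices outside $U$ that it touches.

Each of these $v$ vertices has degree at least $2$ in $F^+$, because it either has positive even degree in $F$ or is interior to a rod. Call it \emph{plain} if the degree is exactly $2$. Partition $N$ into \emph{threads}, which are maximal paths or cycles whose interior vertices are plain.

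\emph{Step 1: some thread has at least $L'$ edges.} Suppose not. By the girth bound, every thread is then a path. Let $t>|N|/L'$ be the number of threads, and let $b$ be the number of the $v$ vertices that are not plain. Each of those is an end of at least three threads, so $3b\le2t$. Each thread has one more edge than it has plain vertices, so
\[
|N|-v=t-b\ge\frac t3>\frac{|N|}{3L'}\ge\frac{(1+\delta)|N|}\ell .
\]
This contradicts \eqref{eq:closed}. Hence $F^+$ contains a path $P$ with $L'$ edges whose interior vertices are plain.

\emph{Step 2: $P\subseteq F$.} A plain vertex has degree $0$ or $2$ in $F$, so either $P\subseteq F$ or $P\cap F=\emptyset$. In the second case, an edge of $P$ lies in a rod contained in $F^+$ whose first and last edges are in $F$. This rod can neither end with an edge of $P$ nor leave $P$ at a plain vertex. It therefore contains $P$, which is impossible because $L'>L$.

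\emph{Step 3: an involution.} By (R1), $P$ contains a rod $P_0$ all of whose vertices are plain. Consider the map $\cQ\mapsto\cQ\,\triangle\,\{P_0\}$. Since $P_0\subseteq F$, it preserves both the condition $\mathrm{ends}(\cQ)\subseteq F$ and the set $Q\setminus F$. It also preserves admissibility, because $Q\subseteq F^+$ and the vertices of $P_0$ have degree $2$ in $F^+$. It reverses the sign $(-1)^{|\cQ|}$, so $\omega(F)=0$.
\end{proof}

\subsection{Positivity}

Let $U$ be closed. A path or cycle in $E(U)$ with $t\ge L$ edges is determined by listing every $(3L/2)$-th vertex together with the last one. The list has $\lceil\frac{2t}{3L}\rceil+1\le2t/L$ entries. Summing over all paths and cycles $Z\subseteq E(U)$ with at least $L$ edges, and using \eqref{eq:params}, we get
\begin{equation}\label{eq:sigma}
\Sigma:=\sum_Z\rho^{(1-\delta)|Z|}\le\sum_{t\ge L}K^{2t/L}\rho^{(1-\delta)t}\le\sum_{t\ge L}\rho^{\delta t}=o(1).
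\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
By (R3), only rods inside $E(U)$ occur in the sum. Exchanging the sums over $F$ and $\cQ$ turns the left side into
\[
\sum_{\cQ\text{ admissible}}(-1)^{|\cQ|}\prod_{e\in E(U)\setminus Q}(1+\rho\xi_e)\prod_{e\in Q\setminus\mathrm{ends}(\cQ)}(\rho^2+\rho\xi_e)\prod_{e\in\mathrm{ends}(\cQ)}\rho\xi_e .
\]
Divide by $\prod_{e\in E(U)}(1+\rho\xi_e)$. The term $\cQ=\emptyset$ becomes $1$. Since $\rho^2+\rho\xi_e=\rho\xi_e(1+\rho\xi_e)$, every other term has absolute value at most $\rho^{|Q|}(1-\rho)^{-2|\cQ|}$.

Group the terms by their union $Q$. The components of $Q$ are paths and cycles with at least $L$ edges, so by (R2) $Q$ contains at most $|Q|/r$ rods. The terms with union $Q$ thus contribute at most
\[
\rho^{|Q|}\left(1+(1-\rho)^{-2}\right)^{|Q|/r}\le\rho^{(1-\delta)|Q|}.
\]
The sum of this bound over all nonempty $Q$ is at most $e^\Sigma-1=o(1)$.
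\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For $|S|\le k$ and $a\in\{\pm1\}^S$, define
\[
\Pr[X_S=a]=2^{-|S|}\sum_{T\subseteq S}m_T\prod_{i\in T}a_i .
\]
These functions have consistent marginals, because $m_T$ does not depend on $S$. Lemma~\ref{lem:cancel} with $U=\emptyset$ gives $m_\emptyset=\omega(\emptyset)=1$, so each has total mass $1$.

To prove nonnegativity, choose a closed set $U\supseteq S$. Let $x$ be uniform in $\{\pm1\}^U$, and put $\xi_{ij}=-x_ix_j$. Then $\prod_{e\in F}\xi_e=(-1)^{|F|}\prod_{i\in\partial F}x_i$. Let $\Phi(x)$ be the left side of Lemma~\ref{lem:pos} at this $\xi$. By Lemma~\ref{lem:cancel},
\[
m_T=\E_x\Big[\Phi(x)\prod_{i\in T}x_i\Big]\qquad\text{for all }T\subseteq S .
\]
Hence $\Pr[X_S=a]=2^{-|S|}\E[\Phi(x)\mid x_S=a]$, which is positive by Lemma~\ref{lem:pos}. So the $X_i$ are $k$-local random variables.

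Finally let $S=\{i,j\}$ be an edge, and put $\Phi_0(x)=\prod_{e\in E(U)}(1+\rho\xi_e)$. A set $C\subseteq E(U)$ with $\partial C=\emptyset$ is an edge-disjoint union of cycles, each longer than $L$. By \eqref{eq:sigma}, the sum of $\rho^{|C|}$ over nonempty such $C$ is at most $e^\Sigma-1=o(1)$. Every $F\subseteq E(U)$ with $\partial F=S$ is the symmetric difference of the edge $ij$ and such a $C$, possibly empty. Expanding the product therefore gives $\E\Phi_0=1+o(1)$ and $\E x_ix_j\Phi_0=-\rho+o(1)$. By Lemma~\ref{lem:pos}, $m_S=-\rho+o(1)$. So every edge is cut with probability $\frac{1+\rho}2-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $\alpha$, apply Theorem~\ref{thm:gap} with $d=\lceil\alpha^{-2}\rceil$, $\delta=3\alpha$, and
\[
\ln\frac1\rho=\frac{6\alpha\ln(4d)}{1-16\alpha}=12\alpha\ln\frac1\alpha+O(\alpha).
\]
This gives
\[
R(\alpha)\le\frac{\frac12+2\alpha}{1-6\alpha\ln\frac1\alpha-O(\alpha)}=\frac12+3\alpha\ln\frac1\alpha+O(\alpha).
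\]
The lower bound for small $\alpha$ was proved in Section~\ref{sec:small}. Since $R$ is nondecreasing and at most $1$, the estimate $R(\alpha)-\frac12=\Theta(\alpha\log\frac2\alpha)$ extends to all of $(0,1]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xc}]
By Theorem~\ref{thm:main}, Sherali-Adams of degree $n^{O(\e/\log(1/\e))}$ has ratio $\frac12+\e$.

For the converse, say that a relaxation is a $(c,s)$-approximation if it has value at most $c$ on all instances with optimum at most $s$. By \cite[Theorem 1.2]{KMR} there are absolute constants $h_0,h_1>0$ with the following property. If degree-$f(n)$ Sherali-Adams is not a $(c,s)$-approximation on $n$ variables, then no LP of size $n^{h_0f(n)}$ is one on $n^{h_1}$ variables. The instances above satisfy this hypothesis with $s/c<\frac12+\e$ and $f(n)=n^{\Omega(\e/\log(1/\e))}$.
\end{proof}

\section{Refined Guarantees, Expansion, and General 2-CSPs}\label{sec:more}

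We now prove Theorem~\ref{thm:more}. In each part we apply Theorem~\ref{thm:ltg} with $\beta=\alpha-1/\sqrt{\ln n}$, so that $\beta\to\alpha$ and $\eta\to0$.

\begin{proof}[Proof of part 1]
Hyperplane rounding leaves the edge $ij$ uncut with probability $\frac1\pi\arccos(-Y_{ij})\le\sqrt{(1+Y_{ij})/2}$. By \eqref{eq:b} and Jensen's inequality, the expected uncut weight is at most $\sqrt{(\e+\eta)/\beta}$. For the second statement, \eqref{eq:c} gives $\sdp(-w)\ge2\e-(1-\alpha)^2-o(1)\ge\e-o(1)$, and we apply Fact~\ref{fact:round}.
\end{proof}

\begin{proof}[Proof of part 2]
Fix a vertex $o$. The indicators $Z_i$ of the events $X_i\ne X_o$ are $(k-1)$-local. Put $s_i=\sqrt{\E Z_i}$ and $M_{ij}=\E[Z_iZ_j]/(s_is_j)$. If $s_i=0$, take row and column $i$ of $M$ from the identity matrix. Then $M$ is $(k-1)$-locally PSD with unit diagonal, and
\[
d_{ij}:=\Pr[X_i\ne X_j]=(s_i-s_j)^2+2s_is_j(1-M_{ij}).
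\]
Define $d'_{ij}$ by the same formula with $Y$ in place of $M$. These numbers are squared Euclidean distances, so $\E_{i\sim j}d'_{ij}\ge\lambda_2\E_{i,j\sim\mu}d'_{ij}$. By \eqref{eq:b} and \eqref{eq:a},
\[
\beta d'_{ij}\le d_{ij}+2\eta(s_i^2+s_j^2),\qquad d_{ij}\le2d'_{ij}+3\eta(s_i^2+s_j^2).
\]
Combining these bounds and using $\lambda_2\le2$, we obtain
\[
\E_{i\sim j}d_{ij}\ \ge\ \frac{\beta\lambda_2}2\E_{i,j\sim\mu}d_{ij}-10\eta\E_{i\sim\mu}s_i^2 .
\]
Since $s_i^2=d_{io}$, averaging over $o\sim\mu$ completes the proof.
\end{proof}

\begin{proof}[Proof of part 3]
An instance consists of a graph and a matrix $\Pi_{ij}\in\{0,1\}^{q\times q}$ for each edge. Let $u$ be the uniform distribution on $[q]$. Drawing the label of each vertex $i$ independently from a distribution $u+s_i$ gives expected value
\[
v_0+\Psi_1(s)+\Psi_2(s),\qquad\Psi_2(s)=\E_{i\sim j}s_i^\top\Pi_{ij}s_j .
\]
Here $v_0$ is the value of a random assignment, $\Psi_1$ is linear, and $|\Psi_2(s)|\le4$. Put $S_i=e_{X_i}-u$. The LP value is $v_0+\E\Psi_1(S)+\E\Psi_2(S)$, so one of the last two terms is at least $\e/2$.

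If $\E\Psi_1(S)\ge\e/2$, then $s=\frac\e{16}\E S$ has value at least $v_0+\e^2/64$.

Otherwise $\E\Psi_2(S)\ge\e/2$. Let $J$ be the orthogonal projection of $\R^q$ onto the vectors with sum zero. Define a symmetric matrix $W$ of order $nq$ by $z^\top Wz=\Psi_2((\frac12Jz_i)_i)$. It has zero diagonal, and $|W|_1\le q^2$. The vectors $2e_{X_i}-\mathbf1$ have $\pm1$ entries and are mapped to $S_i$ by $\frac12J$. Their moment matrix $M$ is therefore $k$-locally PSD with unit diagonal and $\ip{W,M}\ge\e/2$. By \eqref{eq:c}, $\ip{W,Y}\ge\e/4$ for large $n$.

Apply hyperplane rounding to $\tau Y+(1-\tau)I$, where $\tau^2=\e/(8q^2)$. Since $|\arcsin t-t|\le|t|^3$, some sign vector $z$ has
\[
z^\top Wz\ge\frac2\pi\left(\frac{\tau\e}4-\tau^3q^2\right)=\frac{\tau\e}{4\pi}.
\]
Take $s_i=\pm Jz_i/(2q)$, with the common sign chosen so that $\Psi_1(s)\ge0$. Each $u+s_i$ is a distribution, and the resulting value is at least $v_0+\tau\e/(4\pi q^2)$.
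\end{proof}

\appendix
\section{Sparse random graphs}\label{app:graph}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Sample $G(n,d/n)$. With high probability it has $(1+o(1))dn/2$ edges. By the Chernoff bound, a fixed cut has more than $(1+3/\sqrt d)dn/4$ edges with probability at most $e^{-3n/4}=o(2^{-n})$. So with high probability no cut is that large.

For $v\le n^\delta$ put $t=\lfloor v/\ell\rfloor+1$. The expected number of $v$-element sets spanning at least $v+t$ edges is at most
\[
\left(\frac{en}v\right)^v\left(\frac{evd}{2n}\right)^{v+t}\le(4d)^v\left(2dn^{\delta-1}\right)^t\le\left(2dn^{-\delta}\right)^t,
\]
where we used $v\le\ell t$ and $(4d)^\ell=n^{1-2\delta}$. Each $t$ arises from at most $\ell+1$ values of $v$, so the sum over $v$ is $o(1)$. Thus the sparsity condition holds with high probability.

The expected number of cycles of length at most $\ell$ is at most $2d^\ell=o(n)$. Delete one edge from each of them; with high probability this removes $o(n)$ edges. Also delete every edge that has an endpoint of degree greater than $2d$. By the Chernoff bound the expected number of such edges is at most $e^{-d/3}dn$, so with probability at least $\frac12$ there are at most $2e^{-d/3}dn$ of them.

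Deleting edges preserves sparsity. With positive probability, therefore, the resulting graph has the required degree, girth and sparsity, and its Max-Cut value is at most
\[
\frac12\cdot\frac{1+3/\sqrt d}{1-4e^{-d/3}-o(1)}\le\frac12+\frac2{\sqrt d}.\qedhere
\]
\end{proof}

\end{document}
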